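\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{On the rapid evaluation of modular $L$-functions at large height}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The $L$-function of a fixed holomorphic or Maass cusp form can be evaluated at $1/2+it$ in roughly $|t|$ operations by means of the approximate functional equation. The best bound previously known to us, due to Vishe, is $|t|^{7/8+\epsilon}$. We give a deterministic algorithm which needs $|t|^{2/3}(\log|t|)^{O(1)}$ bit operations and $|t|^{1/3}(\log|t|)^{O(1)}$ bits of storage. We also show that the same running time suffices to build a table from which any value in an interval of length $|t|^{2/3}$ can be obtained in polylogarithmic time. The main tool is the principle behind the adaptive Levin method: the Levin equation has slowly varying solutions at low frequencies and near stationary points, as well as at high frequencies. We choose these solutions so that they also vary slowly with the index of a Fourier coefficient. This turns large families of oscillatory integrals into sums which can be read from a small number of fast Fourier transforms.
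\end{abstract}

\section{Introduction}

Let $f$ be a holomorphic or Maass cusp form of level $N$, and let
\begin{equation}
L(f,s)=\sum_{n=1}^\infty \frac{\lambda_f(n)}{n^{s}}
\end{equation}
be its $L$-function, normalized so that the critical line is $\Re s=1/2$. Examples include the $L$-functions of elliptic curves over $\mathbb{Q}$ and that of Ramanujan's form $\Delta$. We regard $f$ and $A>0$ as fixed, and ask how quickly $L(f,1/2+it)$ can be computed with error $|t|^{-A}$ when $|t|$ is large.

The approximate functional equation has about $|t|$ terms \cite{Rubinstein}. The methods of Odlyzko and Sch\"onhage \cite{OS} and of Booker \cite{Booker} share the cost of such a sum among many values of $t$, but they do not make a single value cheaper. For the Riemann zeta function, where the corresponding sum has $|t|^{1/2}$ terms, Sch\"onhage \cite{Schonhage} obtained the exponent $3/8$, Heath-Brown obtained $1/3$, and Hiary \cite{Hiary} obtained $4/13$. Those algorithms depend on the coefficients of the Dirichlet series being constant. For general cusp forms, the only power saving that we know of is Vishe's bound $O(|t|^{7/8+\epsilon})$ \cite{Vishe}. He writes the $L$-value as an integral over a long curve on a modular surface, cuts the curve into pieces, and handles together those pieces which stay close to one another.

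Here, we lower the exponent from $7/8$ to $2/3$, for every level and for holomorphic and Maass forms alike. Up to powers of $\log|t|$, our algorithm takes time $|t|^{2/3}$ and storage $|t|^{1/3}$ (Theorem~\ref{thm:single}). It reads only the first $O(\log|t|)$ Fourier coefficients of $f$, and $f$ need not be a Hecke eigenform. With storage $|t|^{2/3}$, the same running time gives polylogarithmic access to every value in an interval of length $|t|^{2/3}$ (Theorem~\ref{thm:window}). Thus $|t|^{2/3}$ neighboring values together cost less than one value did before.

The algorithm is built on the Levin method \cite{Levin}. If $p$ solves
\begin{equation}
p'(u)+ig'(u)p(u)=F(u),
\label{eq:levin}
\end{equation}
then $pe^{ig}$ is an antiderivative of $Fe^{ig}$, and an oscillatory integral reduces to two endpoint values. Chen, Serkh and Bremer \cite{CSB} proved that \eqref{eq:levin} has a slowly varying approximate solution in two complementary situations: where $g'$ is nonzero and varies little in ratio, and where $g'$ is small, zeros included. It follows that an integral can be subdivided adaptively, through its stationary points, until the Levin method succeeds on every piece.

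We apply this idea to families of integrals. The $L$-value is a sum of about $|t|$ oscillatory integrals, indexed by a fraction $a/q$ and a Fourier mode $n$, so they cannot be treated one at a time. We let the subdivision follow the stationary point as $n$ changes, and choose solutions of \eqref{eq:levin} which are analytic in $n$. One application of the adaptive Levin method then serves a whole block of values of $n$. What remains, for each of about $|t|/\ell$ fractions, is a sum of the form
\begin{equation}
\sum_{n\lesssim \ell} c(n)E(n)\exp\left(i\alpha n+i\beta\sqrt{n}\right)
\label{eq:model}
\end{equation}
with $E$ slowly varying. For typical fractions, only about $\ell$ values of $\beta$ need to be distinguished, and for each of them a fast Fourier transform (FFT) of length about $\ell$ accounts for every $\alpha$. The total cost is $|t|/\ell+\ell^2$, and we take $\ell\approx|t|^{1/3}$.

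Several of the ingredients are due to others. Rotating the contour of the Mellin integral goes back to Lagarias and Odlyzko \cite{LO}, and we use it as Vishe does. The passage from a Farey dissection to sums like \eqref{eq:model} is the core of Jutila's proof \cite{Jutila} of Good's bound $L(f,1/2+it)=O(|t|^{1/3+\epsilon})$ \cite{Good}. It was extended to Maass forms by Meurman \cite{Meurman} and to general level by Booker, Milinovich and Ng \cite{BMN}. Tabulating exponential sums by the FFT and correcting by Taylor expansion is the device of \cite{Schonhage,Hiary}. Our contribution is a form of Jutila's transformation which is accurate to arbitrary order and computable a block at a time, together with a way of organizing the resulting sums that also covers fractions of small height.

Section~\ref{sec:prelim} collects the preliminaries. Section~\ref{sec:levin} analyzes the Levin equation for families of integrals, and Section~\ref{sec:arcs} shows that the integrals over Farey arcs form such families. Section~\ref{sec:alg} describes the algorithm and proves the two main theorems. Section~\ref{sec:concl} contains some closing comments.

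\section{Preliminaries}
\label{sec:prelim}

\subsection{Notation and conventions}

Throughout, $T$ is a sufficiently large integer and
\begin{equation}
\ell=\lceil T^{1/3}\rceil,\qquad M=\ell^2,\qquad P=\lceil (A+3)\log T\rceil,\qquad T\le t\le T+M.
\end{equation}
We write $x\lesssim y$ or $x=O(y)$ for $|x|\le Cy$, and $x\asymp y$ for $x\lesssim y\lesssim x$. All such constants may depend on $f$ and $A$, but on nothing else, and $o(1)$ refers to $T\to\infty$.

Costs are counted in bit operations on a random access machine. Real inputs are assumed to be available to as many digits as requested; we use $P^{O(1)}$ digits. A quantity is \emph{quickly computable} if, for every $Q\ge P$, it can be computed with error $e^{-Q}$ in $Q^{O(1)}$ operations. The inequalities between real numbers that select cases below all have room to spare, so they may be tested approximately.

\subsection{Slowly varying functions and block sums}

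\begin{definition}
A function is \emph{slowly varying} on a closed disk if it is analytic, bounded by $e^{O(P)}$ and quickly computable there.
\end{definition}

The radii of our disks lie between $T^{-1}$ and $T$. By Cauchy's estimates, a slowly varying function is approximated on the concentric disk of half the radius, with error $e^{-2P}$, by a Taylor polynomial of degree $O(P)$. Its Taylor coefficients are quickly computable, because the trapezoidal rule for Cauchy's integral on a slightly smaller circle converges geometrically. Hence so are its integrals over segments in the smaller disk.

A \emph{block} $\mathcal{B}$ is a set of $\Delta$ consecutive integers, where $\Delta\le T$ is a power of two. If $n_0$ is its midpoint, then \emph{the disk of} $\mathcal{B}$ is $\{n\in\mathbb{C}:|n-n_0|\le\Delta\}$. When $\Delta=1$, we take the disk to be the single point $n_0$.

\begin{lemma}
\label{lem:table}
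Suppose that numbers $c(n)=O(1)$ are given for $n\in\mathcal{B}$. In $\Delta P^{O(1)}$ operations one can build a table with the following property. For any real $\alpha$ and any $E$ which is slowly varying on the disk of $\mathcal{B}$, the sum
\[
\sum_{n\in\mathcal{B}}c(n)E(n)e^{i\alpha n}
\]
can be computed from the table with error $O(e^{-P})$ in $P^{O(1)}$ operations.
\end{lemma}

\begin{proof}
The case $\Delta=1$ is trivial. Otherwise, use $O(P)$ FFTs to compute the moments
\[
\sum_{n\in\mathcal{B}}c(n)\left(\frac{n-n_0}{\Delta}\right)^j e^{2\pi i l n/\Delta},\qquad 0\le l<\Delta,\quad 0\le j\le CP,
\]
with error $e^{-CP}$, where $C$ is large. Write $\alpha=2\pi l/\Delta+\alpha'$ modulo $2\pi$, with $|\alpha'|\le\pi/\Delta$. The function $E(n)e^{i\alpha'(n-n_0)}$ is slowly varying, and $\mathcal{B}$ lies in the disk of half the radius. Replacing this function by its Taylor polynomial expresses the sum as a combination of $O(P)$ moments with coefficients of size $e^{O(P)}$. The error is $O(\Delta e^{-2P})$.
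\end{proof}

The constant $C$ depends on the constant in the bound $e^{O(P)}$, which is the same for all of the functions $E$ that we use.

\subsection{Cusp forms}

We suppose that $f$ is a cusp form for $\Gamma_1(N)$ of one of two types. Either it is holomorphic of weight $k\ge1$, or it is an even or odd Maass form of weight $k=0$ with eigenvalue $1/4+r^2$, in which case $|\Im r|<1/2$. This includes the newforms for $\Gamma_0(N)$ with character in these weights. The standard facts below can be found in \cite{IK}.

The function $\varphi(z)=(\Im z)^{k/2}f(z)$ is bounded. For $\gamma=\left(\begin{smallmatrix}a&b\\q&d\end{smallmatrix}\right)\in\mathrm{SL}_2(\mathbb{Z})$, the function
\begin{equation}
\varphi_\gamma(z)=\left(\frac{|qz+d|}{qz+d}\right)^k\varphi(\gamma z)
\end{equation}
depends only on $\gamma$ modulo $N$. With $\kappa=2\pi/N$, it has the expansion
\begin{equation}
\varphi_\gamma(x+iy)=\sum_{n\neq0}c_\gamma(n)W(\kappa ny)e^{i\kappa nx}.
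\label{eq:fourier}
\end{equation}
In the holomorphic case, $W(y)=y^{k/2}e^{-y}$ for $\Re y>0$, while $W(y)=0$ for $\Re y<0$ and $c_\gamma(n)=0$ for $n<0$. In the Maass case, $W(y)=W(-y)=y^{1/2}K_{ir}(y)$ for $\Re y>0$, where
\begin{equation}
K_{ir}(y)=\int_0^\infty e^{-y\cosh w}\cos(rw)\,dw .
\label{eq:bessel}
\end{equation}
In both cases $W$ is analytic in the sectors $|\arg(\pm y)|\le\pi/4$, and there
\begin{equation}
|W(y)|\lesssim e^{-|y|/2}.
\label{eq:Wbound}
\end{equation}
It is quickly computable in these sectors for $|y|\ge T^{-O(1)}$; in the Maass case, one truncates \eqref{eq:bessel} and integrates piecewise Taylor expansions.

We fix $\theta_0\ge1$ such that $W$ has no zero on $[\theta_0,\infty)$. Taking $\kappa|n|y=\theta_0$ in \eqref{eq:fourier} shows that $c_\gamma(n)=O(1)$. Since $\varphi$ has period $1$, the coefficient $c_I(n)$ vanishes unless $N$ divides $n$. Up to a constant factor, which we ignore,
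\begin{equation}
L(f,s)=\sum_{n\ge1}c_I(Nn)\,n^{1/2-s}\qquad(\Re s>3/2).
\end{equation}
Replacing $f(z)$ by $\overline{f(-\overline z)}$ conjugates these coefficients, so it is enough to compute $L(f,1/2-it)$ for positive $t$.

The next lemma uses the sampling technique of Hejhal \cite{Hejhal}.

\begin{lemma}
\label{lem:coefs}
Let $H\le T^{1/2}$. From the first $O(P)$ Fourier coefficients of $f$, all $c_\gamma(n)$ with $|n|\le H$ can be computed with error $e^{-P}$ in $HP^{O(1)}$ operations.
\end{lemma}

\begin{proof}
Fix representatives $\gamma$ modulo $N$. As $z$ runs over one period of the line $\kappa\Im z=\theta_0$, the points $\gamma z$ stay in a fixed compact set. So $\varphi_\gamma(z)$ can be computed there with error $e^{-CP}$, for any fixed $C$, from $O(P)$ coefficients of $f$. We apply a discrete Fourier transform to $O(P)$ equispaced samples and divide by $W(n\theta_0)$, which is at least $e^{-O(|n|)}$ in magnitude. This gives the first $O(P)$ coefficients of every $\varphi_\gamma$.

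We can now evaluate $\varphi_\gamma$ with error $O(e^{-2P})$ at any point with $\Im z\ge1/T$ in $P^{O(1)}$ operations. Indeed, the usual reduction algorithm moves the point to height at least $1/2$, where $O(P)$ terms of \eqref{eq:fourier} suffice. For each power of two $\Delta\le H$, sample $\varphi_\gamma$ at $O(\Delta P)$ equispaced points of the line $\kappa\Delta\Im z=\theta_0$ and apply the FFT. The aliasing error is $O(e^{-2P})$ by \eqref{eq:Wbound}. Since $|W|$ is bounded below on $[\theta_0,2\theta_0]$, we recover $c_\gamma(n)$ for $\Delta\le|n|<2\Delta$.
\end{proof}

\subsection{An integral representation}

We set $\theta=\theta_0/T$ and
\begin{equation}
I(t)=\int_{-\infty}^\infty\varphi\left(e^{\xi+i\theta}\right)e^{-it\xi}\,d\xi .
\label{eq:I}
\end{equation}

\begin{lemma}
\label{lem:ray}
We have $I(t)=G(t)L(f,1/2-it)$, where $|G(t)|\asymp T^{-1/2}$ and $G(t)$ can be computed with error $O(e^{-P})$ in $P^{O(1)}$ operations. The range $|\xi|\ge2\log T$ contributes $O(e^{-P})$ to \eqref{eq:I}.
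\end{lemma}

\begin{proof}
The expansions at the cusps $\infty$ and $0$ show that $\varphi(e^{\xi+i\theta})=O(\exp(-c\theta e^{|\xi|}))$ for $e^{|\xi|}\ge T$, with $c>0$. This proves the last claim, and shows that the left-hand side of
\[
\int_0^\infty\varphi(\rho e^{i\theta})\rho^{s-3/2}\,d\rho=(2\pi)^{1/2-s}\left(G_+(s)+\varepsilon G_-(s)\right)L(f,s)
\]
is entire. Here $\varepsilon=\pm1$ is the parity of a Maass form, and
\[
G_\pm(s)=\int_0^\infty W(\pm\rho\sin\theta)e^{\pm i\rho\cos\theta}\rho^{s-3/2}\,d\rho .
\]
The identity follows from termwise integration for $\Re s>3/2$, and extends analytically to $s=1/2-it$.

In the holomorphic case, $G_-=0$ and
\[
G_+=(\sin\theta)^{k/2}\,\Gamma(k/2-it)\,e^{i(\pi/2-\theta)(k/2-it)},
\]
so the claims follow from Stirling's series. In the Maass case, \eqref{eq:bessel} gives
\[
G_\pm=(\sin\theta)^{1/2}\,\Gamma(s)\int_0^\infty\cos(rw)\left(\sin\theta\cosh w\mp i\cos\theta\right)^{-s}dw .
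\]
With the lower sign, the base of the power has positive argument, and so $G_-=O(e^{-\pi t/2})$. With the upper sign,
\begin{equation}
G_+=(\sin\theta)^{1/2}\,\Gamma(s)(-i\cos\theta)^{-s}\int_0^\infty\cos(rw)(1+iZ)^{-s}\,dw,\qquad Z=\tan\theta\cosh w .
\label{eq:Gplus}
\end{equation}
The factor before the integral has magnitude $\asymp T^{-1/2}$. We have
\[
|(1+iZ)^{-s}|=(1+Z^2)^{-1/4}e^{-t\arctan Z}.
\]
This is at most $\exp(-\frac{\pi}{4}\theta_0\cosh w)$ for $Z\le1$, and at most $Z^{-1/2}e^{-\pi t/4}$ for $Z\ge1$. As $|\Im r|<1/2$, the second range contributes an exponentially small amount. By dominated convergence, the integral in \eqref{eq:Gplus} tends to $K_{ir}(\theta_0)\ne0$, uniformly in $t$. The same bounds allow us to truncate it at $\cosh w=O(P)$. The integrand is slowly varying on disks of radius $1/2$ centered in the remaining range, so the integral can be computed as claimed.
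\end{proof}

\subsection{A Farey dissection}

Let $\mathcal{F}$ consist of $0/1$, $1/0$ and the reduced fractions $a/q$ with $a,q\ge1$ and $aq\le M$. The logarithms of the mediants of consecutive members of $\mathcal{F}$ divide the $\xi$-axis into intervals, one for each member. We call these intervals \emph{arcs}.

\begin{lemma}
\label{lem:farey}
The arcs of $0/1$ and $1/0$ are $\xi\le-\log(M+1)$ and $\xi\ge\log(M+1)$. The arc of any other $a/q\in\mathcal{F}$ can be found in $P^{O(1)}$ operations, and it lies within distance $\sqrt2/(\ell\sqrt m)$ of $\log(a/q)$, where $m=aq$.
\end{lemma}

\begin{proof}
The first claim is clear. For the others, the symmetry $a/q\mapsto q/a$ lets us consider only the right endpoint. The equation $a'q-aq'=1$ has a solution with $0\le q'<q$ and $1\le a'\le a$. Add to $(a',q')$ the largest multiple of $(a,q)$ for which $a'q'\le M$ remains true; then $(a+a')(q+q')>M$. A fraction strictly between $a/q$ and $a'/q'$ has numerator at least $a+a'$ and denominator at least $q+q'$. Hence $a'/q'$ is the successor of $a/q$ in $\mathcal{F}$.

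Put $D=a(q+q')$, so that $D+1=q(a+a')$. The ratio of the mediant to $a/q$ is $1+1/D$, and $2D^2\ge D(D+1)>mM$.
\end{proof}

\section{Analysis of the Levin equation}
\label{sec:levin}

The principal result of this section is Theorem~\ref{thm:family}, which carries out the adaptive Levin method for a block of integrals at once. It rests on two lemmas which play the roles of the two existence theorems in Section~3 of \cite{CSB}. We work with analytic functions and explicit solutions, because we need exponential accuracy and analytic dependence on a parameter. The series in the first lemma is the classical one obtained by repeated integration by parts (see, for instance, \cite{Olver}).

\begin{lemma}
\label{lem:high}
Let $K$ be a positive integer. Wherever $F$ and $g$ are analytic and $g'\ne0$, define
\begin{equation}
F_0=F,\qquad F_{j+1}=-\left(\frac{F_j}{ig'}\right)',\qquad p=\sum_{j=0}^{K-1}\frac{F_j}{ig'} .
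\label{eq:p}
\end{equation}
Then $p'+ig'p=F-F_K$. If $|F|\le B$ and $|g'|\ge\Lambda$ on the disk $|u-u_0|\le\rho$, and $\Lambda\rho\ge eK$, then
\[
|p(u_0)|\le2B/\Lambda\qquad\text{and}\qquad|F_K(u_0)|\le Be^{-K}.
\]
If, moreover, $K=O(P)$ and $F$ and $g'$ are slowly varying on that disk, then $p(u_0)$ is quickly computable.
\end{lemma}

\begin{proof}
We have $p'+ig'p=\sum_{j<K}(F_j-F_{j+1})$, which telescopes. By induction and Cauchy's estimate,
\[
|F_j|\le B\left(\frac{K}{\Lambda\rho}\right)^j\le Be^{-j}\qquad\text{for }|u-u_0|\le\rho\left(1-\frac jK\right).
\]
This gives both bounds. Finally, $p(u_0)$ is obtained from the first $K$ Taylor coefficients of $F$ and $g'$ by $K^{O(1)}$ arithmetic operations on truncated power series. The intermediate values, and the reciprocal of the only divisor $g'(u_0)$, are bounded by $\exp(P^{O(1)})$. So only $P^{O(1)}$ digits are lost.
\end{proof}

Formula \eqref{eq:p} does not involve the disk. It defines a single function, which depends analytically on any parameter on which $F$ and $g$ do.

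\begin{lemma}
\label{lem:low}
Suppose that $F$ and $g$ are slowly varying on $|u-u_0|\le\rho\le1$, and that $|g(u)-g(u_0)|\lesssim P$ there. Then, whether or not $g'$ has zeros,
\[
p(u)=\int_{u_0}^uF(w)e^{i(g(w)-g(u))}\,dw
\]
solves \eqref{eq:levin} and is slowly varying on $|u-u_0|\le\rho/2$.
\end{lemma}

\begin{proof}
Differentiation gives \eqref{eq:levin}. The functions $Fe^{i(g-g(u_0))}$ and $e^{-i(g-g(u_0))}$ are slowly varying, and $p$ is the product of the second with an integral of the first.
\end{proof}

We now describe the families of interest. Let $\mu\in\{1,2\}$, $\eta\in\{1,-1\}$ and $1/T\le\nu\lesssim1$, and put
\begin{equation}
g(u,n)=
\begin{cases}
-\eta\left(tu+\nu ne^{-u}\right)&\text{if }\mu=1,\\
-\eta\left(te^u+\nu ne^{-u}\right)&\text{if }\mu=2.
\end{cases}
\label{eq:g}
\end{equation}
Let $\mathcal{B}$ be a block of nonzero integers with length $\Delta$ and midpoint $n_0$, where $|n_0|\le T^{1/2}$. For $n$ near $n_0$, let
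\[
u_n=\frac1\mu\log\frac{\pm\nu n}{t},
\]
with the sign of $n_0$. If $n_0>0$, then $u_n$ is the stationary point of $g(\cdot,n)$, and the critical value is
\begin{equation}
\psi(n)=g(u_n,n)=
\begin{cases}
-\eta t\left(1+\log(\nu n/t)\right)&\text{if }\mu=1,\\
-2\eta\sqrt{\nu tn}&\text{if }\mu=2.
\end{cases}
\label{eq:psi}
\end{equation}
The \emph{frequency} of the block is $\lambda=t$ if $\mu=1$, and $\lambda=\sqrt{\nu t|n_0|}$ if $\mu=2$.

Let $u_-<u_+$ be real numbers of size $O(\log T)$. The stationary point crosses $u_+$ when $n$ equals
\[
n_*=te^{\mu u_+}/\nu .
\]
We call $\mathcal{B}$ \emph{admissible} if $\Delta=1$ or
\begin{equation}
\Delta\le10^{-3}\min\left\{|n_0|,\ |n_0-n_*|\right\}.
\label{eq:adm}
\end{equation}
Finally, let $\Omega$ be the set of $(u,n)\in\mathbb{C}^2$ with
\[
u_--1\le\Re u\le u_++1,\qquad|\Im u|\le\tfrac1{10},\qquad|n-n_0|\le\tfrac1{10}|n_0| .
\]

\begin{theorem}
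\label{thm:family}
Suppose that $\mathcal{B}$ is admissible, that $\lambda\gtrsim T^{1/6}$ and that $u_-\le u_{n_0}-2$. Suppose also that $F$ is analytic and quickly computable on $\Omega$, with
\begin{enumerate}
\item $|F|\le e^{C_1P}$ on $\Omega$ for a constant $C_1$, and
\item $|F|\le e^{-P}$ on the part of $\Omega$ where $\Re u\le u_-+1$.
\end{enumerate}
Then there are functions $E$ and $S$, slowly varying on the disk of $\mathcal{B}$, such that
\begin{equation}
\int_{u_-}^{u_+}F(u,n)e^{ig(u,n)}\,du=E(n)e^{ig(u_+,n)}+S(n)e^{i\psi(n)}+O\left(Pe^{-P}\right)
\label{eq:family}
\end{equation}
for all $n\in\mathcal{B}$. The second term is absent if $n_0<0$.
\end{theorem}

\begin{proof}
Primes denote derivatives in $u$. If $n_0>0$, then $-\eta g'$ equals $t(1-e^{u_n-u})$ for $\mu=1$ and $2\sqrt{\nu tn}\sinh(u-u_n)$ for $\mu=2$. On $\Omega$ we have $|\Im(u-u_n)|\le1/4$, and therefore
\begin{equation}
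|g'|\gtrsim\lambda\min\{1,|u-u_n|\},\qquad\text{and}\qquad|g'|\lesssim\lambda|u-u_n|\ \text{ if }|u-u_n|\le1 .
\label{eq:gprime}
\end{equation}
If $n_0<0$, then $-\eta g'$ equals $t(1+e^{u_n-u})$ or $2\sqrt{-\nu tn}\cosh(u-u_n)$, so that $|g'|\gtrsim\lambda$ on $\Omega$.

Let $K=\lceil(C_1+1)P\rceil$, let $p(u,n)$ be given by \eqref{eq:p}, and put
\[
h=C\sqrt{P/\lambda}
\]
for a large constant $C$. Note that $h=o(1)$. For $n$ in the disk of $\mathcal{B}$, we call a point $u$ with $u_-\le\Re u\le u_+$ and $|\Im u|\le1/20$ \emph{regular} if $n_0<0$ or $|u-u_n|\ge h$.

At a regular point, we apply Lemma~\ref{lem:high} with $\rho=\min\{1,|u-u_n|\}/20$ if $n_0>0$, and with $\rho=1/20$ if $n_0<0$. We may take $\Lambda\gtrsim\lambda\rho$, so that $\Lambda\rho\gtrsim\lambda h^2=C^2P$. This exceeds $eK$ once $C$ is large. Consequently, $p$ is analytic near $(u,n)$ and quickly computable there, with
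\[
|p(u,n)|\le e^{C_1P}\qquad\text{and}\qquad|F_K(u,n)|\le e^{-P}.
\]
The point $u_-$ is regular, and the second assumption on $F$ gives $|p(u_-,n)|\le e^{-P}$. If $n\in\mathcal{B}$ and $[u',u'']$ is a real interval of regular points, then $g$ is real on it and
\begin{equation}
\int_{u'}^{u''}Fe^{ig}\,du=\left[pe^{ig}\right]_{u'}^{u''}+O\left(Pe^{-P}\right).
\label{eq:piece}
\end{equation}

If $n_0<0$, we apply \eqref{eq:piece} to $[u_-,u_+]$ and take $E(n)=p(u_+,n)$. We now suppose that $n_0>0$, and let $\delta=u_+-u_{n_0}$. Since $|n_0-n_*|/n_0=|e^{\mu\delta}-1|$, admissibility implies that
\begin{equation}
|u_n-u_{n_0}|\le\tfrac1{50}\min\{1,|\delta|\}
\label{eq:drift}
\end{equation}
for all $n$ in the disk of $\mathcal{B}$. There are three cases.

\emph{The stationary point is beyond the interval: $\delta\le-2h$.} By \eqref{eq:drift}, every point of $[u_-,u_+]$ is regular for every $n$ in the disk. We take $E(n)=p(u_+,n)$ and $S=0$.

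\emph{The stationary point is inside the interval: $\delta\ge2h$.} For $n\in\mathcal{B}$, we divide $[u_-,u_+]$ at $u_n-h$ and $u_n+h$, and apply \eqref{eq:piece} to the two outer pieces. This gives \eqref{eq:family} with $E(n)=p(u_+,n)$ and
\[
S(n)=\int_{-h}^hF(u_n+w,n)e^{i\Theta(w,n)}\,dw+p(u_n-h,n)e^{i\Theta(-h,n)}-p(u_n+h,n)e^{i\Theta(h,n)},
\]
where $\Theta(w,n)=g(u_n+w,n)-g(u_n,n)$. For complex $n$ in the disk, the points $u_+$ and $u_n\pm h$ are still regular, by \eqref{eq:drift}. So $E$ and $S$ are analytic in $n$. By \eqref{eq:gprime}, $|\Theta|\lesssim\lambda h^2\lesssim P$ for $|w|\le2h$. Hence Lemma~\ref{lem:low} applies to the middle piece, and $E$ and $S$ are slowly varying.

\emph{The stationary point is near the endpoint: $|\delta|<2h$.} We divide the interval at the fixed point $\tilde u=u_+-4h$. By \eqref{eq:drift}, $|u_n-u_+|\le3h$ throughout the disk, so every point of $[u_-,\tilde u]$ is regular. We obtain \eqref{eq:family} with $S=0$ and
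\[
E(n)=\int_{\tilde u}^{u_+}F(u,n)e^{i(g(u,n)-g(u_+,n))}\,du+p(\tilde u,n)e^{i(g(\tilde u,n)-g(u_+,n))}.
\]
By \eqref{eq:gprime}, $|g(u,n)-g(u_+,n)|\lesssim\lambda h^2\lesssim P$ when $|u-u_+|\le6h$. So Lemma~\ref{lem:low} applies on the disk of radius $4h$ about $u_+-2h$, and $E$ is slowly varying.
\end{proof}

The important feature of \eqref{eq:family} is that all of the oscillation in $n$ is explicit. The phase $g(u_+,n)$ is an affine function of $n$, and $\psi$ does not depend on the endpoint.

\section{The integrals over the arcs}
\label{sec:arcs}

We split each bounded arc at $\log(a/q)$ into two \emph{half-arcs}, and call $\log(a/q)$ their \emph{origin}. Each of the two unbounded arcs counts as one half-arc, with origin $\pm\infty$. A \emph{query} is a half-arc together with a point in it. Its \emph{answer} is the integral of $\varphi(e^{\xi+i\theta})e^{-it\xi}$ over the interval between the origin and that point. In this section, we put every answer in a form to which Theorem~\ref{thm:family} applies.

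We first consider a bounded half-arc. Let $m=aq$, and choose $\gamma=\left(\begin{smallmatrix}a&b\\q&d\end{smallmatrix}\right)\in\mathrm{SL}_2(\mathbb{Z})$. For $z=(a/q)e^{v+i\theta}$ with $v$ real,
\[
\gamma^{-1}z=-\frac dq+\frac1{m(1-e^{v+i\theta})}=x_0+\frac{-X(v)+iY(v)}m,
\]
where
\[
x_0=-\frac dq+\frac1{2m},\qquad X(v)=\frac{\sinh v}{2(\cosh v-\cos\theta)},\qquad Y(v)=\frac{\sin\theta}{2(\cosh v-\cos\theta)} .
\]
Since $q\gamma^{-1}z+d=1/(a-qz)$, we have
\[
\varphi(z)=\omega(v)\varphi_\gamma(\gamma^{-1}z),\qquad\omega(v)=\left(\frac{|1-e^{v+i\theta}|}{1-e^{v+i\theta}}\right)^k .
\]
The interval of integration consists of the points $\xi=\log(a/q)+\eta v$ with $0<v\le e^{u_+}$, where $\eta=\pm1$. By Lemma~\ref{lem:farey},
\begin{equation}
e^{u_+}\le\sqrt2/(\ell\sqrt m).
\label{eq:V}
\end{equation}
We insert \eqref{eq:fourier}, use that $X$ is odd and $Y$ is even, and substitute $v=e^u$. The answer becomes
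\begin{equation}
\omega_0\sum_{n\ne0}c_\gamma(n)e^{i\kappa nx_0}\int_{-\infty}^{u_+}F(u,n)e^{ig(u,n)}\,du .
\label{eq:answer}
\end{equation}
Here $\omega_0=(a/q)^{-it}$, the phase $g$ is given by \eqref{eq:g} with $\mu=2$ and $\nu=\kappa/m$, and
\begin{equation}
F(u,n)=v\,\omega(\eta v)\,W(\nu nY(v))\exp\left(-i\eta\nu n\left(X(v)-\frac1v\right)\right).
\label{eq:F2}
\end{equation}

On an unbounded half-arc, we write $\xi=\eta u$ with $u\le u_+\le-\log(M+1)$. The answer again has the form \eqref{eq:answer}, now with $\mu=1$, $\nu=\kappa\cos\theta$, $x_0=0$ and
\begin{equation}
F(u,n)=W\left(\nu ne^{-u}\tan\theta\right).
\label{eq:F1}
\end{equation}
For $\eta=-1$, we take $\gamma=I$ and $\omega_0=1$. For $\eta=1$, we take $\gamma=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ and $\omega_0=(-e^{-i\theta})^k$.

\begin{lemma}
\label{lem:arcs}
There are constants $C_0$, $C_1$ and $C_2$ with the following properties. Let $H$ be the least power of two exceeding $C_0\ell P$. For an admissible block with $1\le|n_0|\le H$, define $u_-$ by
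\[
e^{\mu u_-}=\frac{\nu|n_0|\theta}{C_2P}.
\]
Then, for every query,
\begin{enumerate}
\item the terms with $|n|>H$ contribute $O(e^{-P})$ to \eqref{eq:answer};
\item $\int_{-\infty}^{u_-}|F(u,n)|\,du\lesssim e^{-P}$ for every $n$ in the block; and
\item if $u_-<u_+$, then the hypotheses of Theorem~\ref{thm:family} hold.
\end{enumerate}
\end{lemma}

\begin{proof}
For complex $v$ with $\theta/|v|=o(1)$ and $|v|=o(1)$, Taylor expansion gives
\begin{equation}
Y(v)=\frac{\theta}{v^2}(1+o(1)),\qquad X(v)-\frac1v=O\left(|v|+\frac{\theta^2}{|v|^3}\right).
\label{eq:XY}
\end{equation}
In the same range, with $|\arg v|\le1/10$, the function $\omega(\eta v)$ has a bounded analytic continuation. Indeed, up to sign, it is the $k$-th power of the principal square root of $(1-e^{\eta v-i\theta})/(1-e^{\eta v+i\theta})$, a number close to $1$.

\emph{First claim.} If $\mu=2$, then $Y$ is decreasing for $v>0$. The right-hand side of \eqref{eq:V} lies between $\sqrt2/M$ and $\sqrt2/\ell$, where \eqref{eq:XY} applies. So $\nu Y(v)\gtrsim\theta\ell^2\gtrsim1/\ell$ on the whole half-arc. If $\mu=1$, then $\nu e^{-u}\tan\theta\gtrsim e^{u_+-u}/\ell$. In either case, \eqref{eq:Wbound} bounds the terms with $|n|>H$ by $O(\ell e^{-cH/\ell})$ with $c>0$. This is $O(e^{-P})$ for a large $C_0$, which we now fix.

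\emph{Second claim.} If $\mu=2$, then $m\le M$ and $|n_0|\lesssim\ell P$ give
\begin{equation}
\theta e^{-u_-}\lesssim\sqrt{C_2P/\ell}\qquad\text{and}\qquad e^{u_-}\lesssim1/\ell .
\label{eq:vminus}
\end{equation}
So \eqref{eq:XY} applies at $v=e^{u_-}$, and by monotonicity the argument of $W$ has magnitude at least $C_2P/2$ for all real $u\le u_-$. Since $|F|=e^u|W|$ for real $u$ and $n$, the claim follows from \eqref{eq:Wbound} when $C_2\ge4$. If $\mu=1$, that argument has magnitude at least $C_2Pe^{u_--u}/2$, and the claim follows in the same way.

\emph{Third claim.} We have $\lambda\gtrsim\sqrt{t/M}\gtrsim T^{1/6}$. Also,
\[
u_{n_0}-u_-=\frac1\mu\log\frac{C_2P}{t\theta},
\]
which tends to infinity. Now let $(u,n)\in\Omega$ and $v=e^u$. If $\mu=2$, then \eqref{eq:V} and \eqref{eq:vminus} show that \eqref{eq:XY} applies. For both values of $\mu$, the argument of $W$ is therefore
\[
(1+o(1))\,\nu n\theta v^{-\mu},
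\]
which lies in one of the sectors of \eqref{eq:Wbound}. So $F$ is analytic and quickly computable on $\Omega$.

It remains to bound the exponential in \eqref{eq:F2}. By \eqref{eq:V} and \eqref{eq:vminus},
\begin{equation}
\nu|n||v|\lesssim\frac Hm\cdot\frac1{\ell\sqrt m}\lesssim P
\qquad\text{and}\qquad
\frac{\nu|n|\theta^2}{|v|^3}\lesssim C_2P\,\theta e^{-u_-}=o(1).
\label{eq:remainder}
\end{equation}
Hence, in both cases,
\[
|F|\le\exp\left(C_1P-\tfrac13\nu|n|\theta|v|^{-\mu}\right)
\]
with a constant $C_1$ that does not depend on $C_2$. This is the first assumption on $F$. When $\Re u\le u_-+1$, we have $\nu|n|\theta|v|^{-\mu}\ge C_2P/10$. So the second assumption holds if $C_2=30(C_1+1)$.
\end{proof}

The first estimate in \eqref{eq:remainder} is what keeps the phase in the one-parameter form $\beta\sqrt n$, even for the fractions of smallest height.

\section{The algorithm}
\label{sec:alg}

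We first describe a procedure which answers a collection of queries for one value of $t$. A \emph{dyadic block} is a set of the form $\pm\{j\Delta+1,\ldots,(j+1)\Delta\}$ contained in $\pm\{1,\ldots,H\}$, where $\Delta$ is a power of two. The lengths of all the dyadic blocks sum to $O(H\log H)$. For the fraction $a/q$, the phase \eqref{eq:psi} is
\[
\psi(n)=-\eta\beta(m)\sqrt n,\qquad\beta(m)=2\sqrt{\kappa t/m},\qquad m=aq .
\]

The procedure begins by computing the coefficients $c_\gamma(n)$ for $|n|\le H$ via Lemma~\ref{lem:coefs}. Then, for each power of two $m_1\le M$, it sets
\[
R=\ell/\sqrt{m_1}\ge1
\]
and divides $[m_1,2m_1)$ into $\ell$ intervals of equal length, which we call \emph{bins}. For each bin in turn, it performs the following steps.

\begin{enumerate}
\item Let $\beta_0$ be the value of $\beta$ at the left end of the bin. For every $\gamma$ modulo $N$ and every dyadic block, build the table of Lemma~\ref{lem:table} for the sequence $c_\gamma(n)$. For the positive blocks, also build the tables for the two sequences $c_\gamma(n)e^{\pm i\beta_0\sqrt n}$.

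\item Run through the fractions $a/q\in\mathcal{F}$ with $aq$ in the bin, by looping over the smaller of $a$ and $q$. For each one, find its arc and a matrix $\gamma$, and apply Steps 3 and 4 to each query on its two half-arcs.

\item Bisect $\pm\{1,\ldots,H\}$ repeatedly until every block has $\Delta=1$ or satisfies
\begin{equation}
\Delta\le10^{-3}\min\left\{|n_0|/\sqrt R,\ |n_0-n_*|\right\}.
\label{eq:split}
\end{equation}
These blocks are admissible. Discard those for which $u_+\le u_-$.

\item On each remaining block, replace the integrals in \eqref{eq:answer} by the right-hand side of \eqref{eq:family}. Evaluate the resulting sums over $n$ from the tables, as explained in the proof below. Add the results and multiply by $\omega_0$.

\item Erase the tables.
\end{enumerate}

The queries on an unbounded half-arc are answered by Steps 3 and 4 with $R=1$, using tables for the sequences $c_\gamma(n)$ and $c_\gamma(n)e^{i\psi(n)}$.

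\begin{lemma}
\label{lem:cost}
Suppose that there are $O(R)$ queries on each bounded half-arc and $O(MP)$ on each unbounded one, and that they can be generated in $P^{O(1)}$ operations each. Then the procedure uses $MP^{O(1)}$ operations and $\ell P^{O(1)}$ bits of working storage. The errors in its answers sum to at most $TP^{O(1)}e^{-P}$.
\end{lemma}

\begin{proof}
We first show that Step 4 costs $P^{O(1)}$ operations per block. The phase $\kappa nx_0+g(u_+,n)$ is real and affine in $n$, so the sum involving $E$ is of the form treated in Lemma~\ref{lem:table}. On an unbounded half-arc, the same is true of the sum involving $S$, because $e^{i\psi(n)}$ is part of the tabulated sequence.

On a bounded half-arc, we have $\beta(m_1)\lesssim\sqrt{T/m_1}\le R\sqrt\ell$. A bin has length $m_1/\ell$, and hence
\begin{equation}
|\beta(m)-\beta_0|\lesssim R/\sqrt\ell .
\label{eq:beta}
\end{equation}
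On the disk of a positive block satisfying \eqref{eq:split}, write
\[
\sqrt n=\sqrt{n_0}+\frac{n-n_0}{2\sqrt{n_0}}+\sigma(n),\qquad|\sigma(n)|\lesssim\frac{\Delta^2}{n_0^{3/2}}\lesssim\frac{\sqrt{n_0}}R .
\]
Together with \eqref{eq:beta}, this gives
\[
|(\beta(m)-\beta_0)\sigma(n)|\lesssim\sqrt{H/\ell}\lesssim\sqrt P .
\]
So $S(n)e^{-i\eta(\beta(m)-\beta_0)\sigma(n)}$ is slowly varying. The product $S(n)e^{i\psi(n)}$ equals this function times $e^{-i\eta\beta_0\sqrt n}$ times an exponential with a real affine phase. Lemma~\ref{lem:table} therefore applies, with one of the tables of Step 1. Blocks with $\Delta=1$ are single terms, which are evaluated directly.

Next we count operations. There are $O(\ell\log T)$ bins. Step 1 costs $HP^{O(1)}=\ell P^{O(1)}$ for each of them, for a total of $MP^{O(1)}$. In Step 2, the smaller of $a$ and $q$ is at most $\ell$. So the enumeration costs $\ell P^{O(1)}$ per bin, plus $P^{O(1)}$ for each pair $(a,q)$ with $aq\le M$. There are $O(M\log M)$ such pairs.

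A block of length $\Delta$ is bisected in Step 3 only if its midpoint lies within $O(\Delta\sqrt R)$ of $0$ or within $O(\Delta)$ of $n_*$. There are $O(\sqrt R)$ such blocks of each length, so a query produces $O(\sqrt R\log T)$ blocks. The range $[m_1,2m_1)$ contains $O(m_1\log T)$ fractions, each with $O(R)$ queries. The number of blocks arising from this range is thus at most a constant times
\[
m_1R^{3/2}\log^2T=m_1^{1/4}\ell^{3/2}\log^2T\le M\log^2T .
\]
There are $O(\log T)$ values of $m_1$. The unbounded half-arcs produce $O(MP\log T)$ blocks. This proves the bound on the running time.

Only the coefficients and the tables of one bin are stored at any time, and these occupy $HP^{O(1)}$ bits.

Finally, there are $MP^{O(1)}$ queries, each involving $O(H)$ values of $n$. By Lemmas~\ref{lem:table} and \ref{lem:arcs} and Theorem~\ref{thm:family}, each value of $n$ contributes an error $O(Pe^{-P})$. This includes the effect of the errors in the coefficients, since the integrals in \eqref{eq:answer} are $O(P)$. As $MH\le TP^{O(1)}$, the last claim follows.
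\end{proof}

We can now prove the main results. In both, $f$ is a fixed holomorphic cusp form, or an even or odd Maass cusp form of weight zero, for $\Gamma_1(N)$. It is specified by its weight or spectral parameter and its first $O(\log T)$ Fourier coefficients, and $A>0$ is fixed.

\begin{theorem}
\label{thm:single}
For all sufficiently large $t$, with $T=\lfloor t\rfloor$, the values $L(f,1/2\pm it)$ can be computed deterministically with error at most $t^{-A}$ using
\[
t^{2/3}(\log t)^{O(1)}\ \text{bit operations}\qquad\text{and}\qquad t^{1/3}(\log t)^{O(1)}\ \text{bits of storage.}
\]
\end{theorem}

\begin{proof}
As noted in Section~\ref{sec:prelim}, it suffices to treat $L(f,1/2-it)$. Place one query on each half-arc, at the end opposite its origin, and keep a running sum of the answers. By Lemma~\ref{lem:cost}, this gives $I(t)$ with error $TP^{O(1)}e^{-P}$ within the stated bounds. We divide by the factor $G(t)$ of Lemma~\ref{lem:ray}. Since $I(t)=O(P)$ and $|G(t)|\asymp T^{-1/2}$, the final error is at most $T^{3/2}P^{O(1)}e^{-P}\le t^{-A}$.
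\end{proof}

\begin{theorem}
\label{thm:window}
For all sufficiently large integers $T$, a table can be computed deterministically in $T^{2/3}(\log T)^{O(1)}$ bit operations with the following property. For any $t\in[T,T+T^{2/3}]$, the values $L(f,1/2\pm it)$ can be obtained from it with error at most $T^{-A}$ in $(\log T)^{O(1)}$ bit operations.
\end{theorem}

\begin{proof}
Again we treat the lower sign. Let $\xi_j=j/M$, where $j$ runs over $O(MP)$ consecutive integers chosen so that the cells $[\xi_j,\xi_{j+1}]$ cover $[-2\log T,2\log T]$. Put
\[
b_j(\tau)=\int_{\xi_j}^{\xi_{j+1}}\varphi\left(e^{\xi+i\theta}\right)e^{-iT\xi}e^{-i\tau(\xi-\xi_j)}\,d\xi .
\]
By Lemma~\ref{lem:ray},
\begin{equation}
I(T+\tau)=\sum_jb_j(\tau)e^{-i\tau j/M}+O\left(e^{-P}\right),\qquad0\le\tau\le M .
\label{eq:window}
\end{equation}
Each $b_j$ is entire, with $|b_j(\tau)|\lesssim M^{-1}e^{|\tau|/M}$. Let $\tau_0,\ldots,\tau_P$ be the Chebyshev nodes of $[0,M]$, and let $\pi_0,\ldots,\pi_P$ be the associated Lagrange polynomials. The standard estimates for Chebyshev interpolation \cite{Trefethen} give
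\[
b_j(\tau)=\sum_{l=0}^Pb_j(\tau_l)\pi_l(\tau)+O\left(M^{-1}e^{-P}\right),\qquad\sum_{l=0}^P|\pi_l(\tau)|\lesssim\log P
\]
on $[0,M]$.

For each $l$, we run the procedure with $t=T+\tau_l$, placing queries at the ends of the half-arcs and at all of the points $\xi_j$. By Lemma~\ref{lem:farey}, a bounded half-arc contains $O(1+\ell/\sqrt m)=O(R)$ of these points, so Lemma~\ref{lem:cost} applies. The points $\xi_j$ and the ends of the half-arcs cut the $\xi$-axis into pieces, and the integral over each piece is an answer or a difference of two answers. We add each of these integrals to the total for the cell containing it. After multiplication by $e^{i\tau_l\xi_j}$, the total for the $j$-th cell is $b_j(\tau_l)$. The errors, summed over $j$, are at most $TP^{O(1)}e^{-P}$.

For each $l$, we then build the table of Lemma~\ref{lem:table} for the sequence $j\mapsto b_j(\tau_l)$, padded with zeros to fill a block. The whole precomputation takes $MP^{O(1)}$ operations. Given $\tau$, these tables yield the $P+1$ sums $\sum_jb_j(\tau_l)e^{-i\tau j/M}$ in $P^{O(1)}$ operations. Combining them with the weights $\pi_l(\tau)$ gives \eqref{eq:window} with error $TP^{O(1)}e^{-P}$. We divide by $G(T+\tau)$ as before.
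\end{proof}

\section{Conclusions}
\label{sec:concl}

We have proved that the $L$-function of a fixed cusp form can be evaluated at height $t$ in $t^{2/3}(\log t)^{O(1)}$ bit operations, and that an interval of length $t^{2/3}$ costs no more than a single point, up to logarithmic factors. The adaptive Levin method supplies an accurate description of each Farey arc's contribution which is uniform in the position of the stationary point. This is what allows the arcs to be cut sharply and the sums over Fourier modes to be shared among them.

The results are asymptotic. We have not implemented the algorithm, optimized the powers of $\log t$, or tracked the dependence on the level. We also prove no lower bound. The exponent $2/3$ is twice that in Good's estimate, just as Heath-Brown's exponent $1/3$ for the zeta function is twice that in the Weyl bound. In our algorithm it comes from balancing the number of arcs against the size of the tables, and we do not know whether it can be lowered.

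\end{document}
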